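# Bernstein–von Mises theorems and supremum-norm rates for Dirichlet process mixtures of normals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nonparametric Bernstein–von Mises theorem for the posterior of a Dirichlet process mixture of normals with a prior on the kernel covariance. It holds uniformly over Hölder classes of test functions. In dimensions one to three it requires no smoothness of the true distribution. We also prove adaptive supremum-norm contraction at the minimax rate, up to logarithms, for self-similar densities, and show that self-similarity cannot be dropped. Consequences include asymptotically exact credible intervals for smooth functionals, exact credible bands for the distribution function, and adaptive confidence bands for the density.

## 1. Introduction

The Dirichlet process mixture of normals models observations $X_1,\dots,X_n\in\mathbb R^d$ as a sample from
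$$p_{F,\Sigma}(x)=\int\phi_\Sigma(x-z)\,F(dz),\qquad F\sim \mathrm{DP}(\alpha),\quad \Sigma\sim G,$$
where $\phi_\Sigma$ is the $N(0,\Sigma)$ density. Shen, Tokdar and Ghosal (2013) proved that its posterior contracts at adaptive, nearly minimax rates in Hellinger distance. Their work builds on Ghosal and van der Vaart (2001, 2007) and Kruijer, Rousseau and van der Vaart (2010).

Shen et al. name interval estimates among the reasons for using the method. A Hellinger rate, however, does not say whether such intervals are valid, or whether the density is estimated well at a given point. To my knowledge, the best previous results on these two questions are as follows.

**Bernstein–von Mises (BvM) theorems.** These are known for the unsmoothed Dirichlet process (Lo, 1983) and for histogram, series and Gaussian process priors (Rivoirard and Rousseau, 2012; Castillo and Nickl, 2014; Castillo and Rousseau, 2015; Rosa, 2026). For mixture priors they are known for the Euclidean parameter of certain semiparametric models (Chae, 2015; Franssen, Nguyen and van der Vaart, 2024). Yiu, Fong, Holmes and Rousseau (2023) obtain one for the prior of Shen et al. after correcting the posterior. For uncorrected nonparametric mixtures they call the problem "a formidable open question".

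**Supremum norm.** Nearly optimal rates for Gaussian mixtures are known for analytic truths (Giné and Nickl, 2011; Scricciolo, 2014). For Hölder densities they are known for other priors, such as wavelet priors (Castillo, 2014; Naulet, 2018).

This paper addresses both questions for the Dirichlet mixture posterior itself. The starting point is that a posterior draw nearly maximizes the likelihood in two senses: against mixtures of every smaller bandwidth, and against all local changes of its own mixing measure. The first property leads to the BvM theorem and the second to the supremum-norm rate.

## 2. Results

**Conventions.** The positive constants $c,C$ may change from line to line. "Polylog" means $(\log n)^C$, and **$a\lesssim b$ means $a\le(\log n)^Cb$** for large $n$. A bandwidth is *small* if it is at most $(\log n)^{-C}$ with $C$ sufficiently large. "W.h.p." means with probability tending to one under the joint law of the data and the posterior draw.

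We write $\mathbb P_n$ for the empirical measure, $|\nu|$ for total variation norm, and $B_r$ for the centred ball of radius $r$. The Hölder space is $C^\gamma$, with the Lipschitz convention for integer $\gamma$, and
$$\|\mu\|_\gamma=\sup\{|\mu g|:\|g\|_{C^\gamma(\mathbb R^d)}\le1\}.$$

**The prior.** The base measure $\alpha$ is a multiple of a nondegenerate Gaussian law. Let $\sigma^2$ and $\underline\sigma^2$ be the largest and smallest eigenvalues of $\Sigma$. For some $\kappa\in(0,2]$ and all $s,t\in(0,1]$, assume
$$G\{\underline\sigma\le s\}\le Ce^{-cs^{-c}},\qquad G\{s^2I\le\Sigma\le(1+t)s^2I\}\ge c(st)^Ce^{-Cs^{-\kappa}}.\tag{G}$$
This covers the inverse-Wishart prior, with $\kappa=2$. It also covers *isotropic* priors $\Sigma=\sigma^2I$ with $\sigma^{-\kappa}$ gamma distributed.

As in Shen et al., put $d^*=\max(d,\kappa)$. Thus $d^*=d$ if $d\ge2$ or $\kappa\le1$. Call $\Sigma$ *balanced* if $\sigma/\underline\sigma\le(\log n)^A$, for an arbitrary fixed $A$. This is automatic for isotropic priors.

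**The truth.** Each result uses some of the following conditions on the true law $P_0$.

- **(T)** $P_0(|X|>r)\le Ce^{-cr^c}$.
- **(R)** For every $\eta>0$ and all large $r$, $\ \sup_{r\le|\omega|\le r^2}|\hat P_0(\omega)|\ge e^{-r^\eta}$.
- **(H$_\beta$)** $P_0$ has a density with $0<f_0(x)\le Ce^{-c|x|^c}$ and $\|\log f_0\|_{C^\beta(B_r)}\le C(1+r)^C$.
- **(S$_\beta$)** For all unit vectors $e$ and all $r\ge C$, $\ \int_{|\omega\cdot e|\ge r}|\hat f_0|^2\ge r^{-2\beta}(\log r)^{-C}$.

Condition (R) only excludes extreme smoothness. It holds for uniform, gamma, beta and Laplace laws, and for every law with an atom. Condition (H$_\beta$) is of the type used by Kruijer et al. Condition (S$_\beta$) is a self-similarity condition of the kind used for adaptive confidence bands (Giné and Nickl, 2010). For small $\epsilon>0$, both hold for
$$f_0(x)\propto e^{-|x|^2/2}\Big\{1+\epsilon\sum_{l\le d}\sum_{j\ge1}j^{-2}2^{-j\beta}\cos(2^jx_l)\Big\}.$$

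Let $P$ be the law with density $p_{F,\Sigma}$, drawn from the posterior. Let $P^*\sim\mathrm{DP}(\alpha+n\mathbb P_n)$ be a draw from the unsmoothed Dirichlet posterior.

**Theorem 1 (coupling).** Let $\gamma>d^*/2$. Suppose that either

(a) $d\le3$ and the data are arbitrary points with $\max_i|X_i|\lesssim1$; or

(b) $d\ge4$ and the data are a sample from a law satisfying (H$_\beta$) with $\beta>d/2-2$.

There are $c>0$ and a coupling such that w.h.p., if $\Sigma$ is balanced and $\sigma$ is small,
$$\sqrt n\,\|P-P^*\|_\gamma\le\sigma^c .$$
In case (a), any $c<\min\{1,\ \min(\gamma,2)-d^*/2\}$ is allowed.

**Theorem 2 (Bernstein–von Mises).** Let $\gamma>d^*/2$. If $d\le3$, assume (T). If $d\ge4$, assume (H$_\beta$) with $\beta>d/2-2$. Suppose one of the following holds.

1. $G$ is isotropic and $P_0$ satisfies (R).
2. $G$ is any prior satisfying (G), such as the inverse-Wishart, and (H$_\beta$) and (S$_\beta$) hold.
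3. $G$ is an isotropic prior conditioned on $\sigma\le s_n=\exp\{-(\log\log n)^2\}$. No further condition is placed on $P_0$.

Then the posterior law of $\sqrt n(P-\mathbb P_n)$ converges weakly, in probability, to the $P_0$-Brownian bridge in $\ell^\infty(\{g:\|g\|_{C^\gamma}\le1\})$.

In particular, if $g\in C^\gamma$ has positive variance under $P_0$, equal-tailed credible intervals for $Pg$ have asymptotically exact coverage and efficient length. The exponent $d/2$ is the threshold for the Hölder ball to be a Donsker class.

Cases 1 and 2 concern fixed, unmodified priors. In case 3, $s_n$ decreases more slowly than any power of $n$, so the polynomially small bandwidths responsible for adaptation are retained. I do not claim a BvM theorem for an untruncated prior at extremely smooth truths, such as a Gaussian.

Put $h_n=n^{-1/(2\beta+d^*)}$ and $\varepsilon_n=h_n^\beta$.

**Theorem 3 (supremum norm).** Assume (H$_\beta$), with any $\beta>0$ and any $d$.

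(a) W.h.p., if $\Sigma$ is balanced, then $\|p_{F,\Sigma}-f_0\|_\infty\lesssim\sigma^\beta+(n\sigma^d)^{-1/2}$.

(b) If (S$_\beta$) also holds, then w.h.p. $\|p_{F,\Sigma}-f_0\|_\infty\lesssim\varepsilon_n$.

(c) Condition (S$_\beta$) cannot be dropped. Let $d=1$, $\kappa\le1$ and $f_0(x)=e^{-|x|}/2$, so that (H$_1$) holds and $\varepsilon_n=n^{-1/3}$. Then w.h.p. $\|p_{F,\Sigma}-f_0\|_\infty\gtrsim n^{-1/4}$.

The rate in (b) is minimax up to logarithms when $d^*=d$.

**Corollary 4 (bands).** Assume (H$_\beta$), (S$_\beta$) and $d^*=d$.

(a) If $d=1$, the posterior law of $t\mapsto\sqrt n(P-\mathbb P_n)(-\infty,t]$ converges weakly, in probability, to the $P_0$-Brownian bridge in $\ell^\infty(\mathbb R)$. Hence uniform credible bands around the empirical distribution function have asymptotically exact coverage.

(b) Let $\hat p$ be the pointwise posterior median. Let $\hat r$ be the posterior quantile of $\|p_{F,\Sigma}-\hat p\|_\infty$ at a fixed level in $(0,1)$. For $C$ large enough, w.h.p. the band $\hat p\pm(\log n)^C\hat r$ contains $f_0$ everywhere and has width $\lesssim\varepsilon_n$.

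## 3. Posterior draws nearly maximize the likelihood

In Sections 3 and 4 the data are arbitrary points with $\max_i|X_i|\lesssim1$. Under (T) this holds w.h.p.

Write $\varphi_h=\phi_{h^2I}$ and $K_h\nu=\varphi_h*\nu$. With $He_j$ the Hermite polynomials, we use
$$|He_j(t)|\le(|t|+\sqrt j)^j,\qquad \|D^k\varphi_1\|_\infty\le\sqrt{k!}.\tag{1}$$
The first bound follows from $He_j(t)=E(t+iY)^j$ with $Y\sim N(0,1)$, and the second from Fourier inversion. Since $\sum_ke^{3|k|}(k!)^{-1/2}<\infty$, Taylor expansion of $\varphi_h$ to degree $m$, at any point of a cube of side $h$, has error on that cube at most
$$Ch^{-d}e^{-3m}.\tag{2}$$

### 3.1 The coupling

Introduce latent variables $Z_i\sim F$ with $X_i\sim N(Z_i,\Sigma)$, and draw $(Z,\Sigma)$ from the posterior. Independently draw standard exponentials $E_1,\dots,E_n$ and a gamma process $\Gamma$ with shape measure $\alpha$. Denote the law of $\Gamma$ by $\mathcal G$. Put
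$$M=\frac{\sum_iE_i\delta_{Z_i}+\Gamma}{n+1},\qquad M^*=\frac{\sum_iE_i\delta_{X_i}+\Gamma}{n+1},\qquad p=\phi_\Sigma*M.$$
By conjugacy, $F=M/|M|$ is a posterior draw. Also $P^*=M^*/|M|$ has law $\mathrm{DP}(\alpha+n\mathbb P_n)$. This is the coupling of Theorem 1.

The mass $|M|$ is gamma distributed with shape $n+|\alpha|$ and rate $n+1$, and is independent of $(F,\Sigma,Z)$. Hence $(M,\Sigma)$ has law
$$\mathcal Z^{-1}e^{\ell(p)}\,\mathcal G(dM)\,G(d\Sigma),\qquad \ell(q)=\sum_i\log q(X_i)-n\int q,\tag{3}$$
where $\mathcal Z$ is the normalizing constant. Given $(M,\Sigma)$, the $Z_i$ are independent with laws $\phi_\Sigma(X_i-z)M(dz)/p(X_i)$.

The next lemma uses the moment matching of Ghosal and van der Vaart (2001).

**Lemma 5.** Let $1\le m\lesssim1$ and $n^{-C}\le h\le1$. Let $W$ be a cube of side $Jh$, $J\in\mathbb N$, inside a centred ball of polylog radius. For every $\nu\ge0$ on $W$ with $|\nu|\le4$,
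$$-\log\mathcal G\big\{\|K_h(M|_W-\nu)\|_\infty+|M(W)-\nu(W)|\le e^{-m}\big\}\lesssim J^d .$$

*Proof.* Split $W$ into cubes of side $h$. On each, Carathéodory's theorem replaces $\nu$ by a measure with at most $(k+1)^d$ atoms and the same moments up to degree $k$. By (2), this changes $K_h\nu$ by at most $e^{-m}/2$ for some $k\lesssim1$.

Now partition $W$ into cells of side about $\epsilon$. The number $J'$ of cells containing an atom is $\lesssim J^d$. Require the $M$-mass of each such cell to be within $\epsilon$ of its atomic mass, and the rest of $W$ to have mass at most $\epsilon$. The additional error is at most $Ch^{-d-1}(J'+1)\epsilon$. This is at most $e^{-m}/2$ for some $\epsilon$ with $\log(1/\epsilon)\lesssim1$.

The cell masses are independent gamma variables with shapes in $[e^{-\text{polylog}},|\alpha|]$. Each of the $J'+1$ requirements therefore has probability at least $e^{-\text{polylog}}$. ∎

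Let $N_{\rm cl}$ be the number of clusters, that is, of distinct values among the $Z_i$.

**Lemma 6.** W.h.p. the following hold.

(a) $\ell(K_h\nu)-\ell(p)\lesssim h^{-d^*}$, simultaneously for all $h\in[n^{-2},1]$ and all finite $\nu\ge0$.

(b) We have $\underline\sigma\ge n^{-C}$, $\ 2n^{-2}\le E_i\le2\log n$, $\ |\Gamma|\le\log n$ and $\big||M|-1\big|\le n^{-1/2}\log n$. Also $\max_i|\Sigma^{-1/2}(X_i-Z_i)|\lesssim1$. Consequently $p(X_i)\ge e^{-\text{polylog}}\phi_\Sigma(0)$ for all $i$.

(c) $N_{\rm cl}\lesssim1+\underline\sigma^{-d^*}$.

*Proof.* We first show that, for all $h,\nu$ as in (a),
$$\log\mathcal Z\ge\ell(K_h\nu)-h^{-d^*}\,\text{polylog}.\tag{4}$$
Let $W$ be a cube of polylog side containing the data. Normalizing $\nu$ and projecting it onto $W$ can only increase $\ell(K_h\nu)$, so assume this has been done.

Put $\nu'=\nu+\mathbb P_n/n$. Then $\ell(K_h\nu')\ge\ell(K_h\nu)-1$ and $K_h\nu'(X_i)\ge cn^{-2}$. Intersect the event of Lemma 5, for $\nu'$ and $m=(\log n)^2$, with
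$$\{M(W^c)\le1/n\}\cap\{h^2I\le\Sigma\le(1+1/n)h^2I\}.$$
On this event $\ell(\phi_\Sigma*M)\ge\ell(K_h\nu')-C$. Lemma 5 and (G) now give (4).

By (3), the event $\ell(p)<\log\mathcal Z-\log n$ has probability at most $1/n$. This proves (a).

Taking $h=n^{-1/d^*}$ and $\nu=\mathbb P_n$ in (4) gives $\log\mathcal Z\ge-n\,$polylog. On the other hand $e^{\ell(p)}\le\underline\sigma^{-nd}$. By (G), the integral of this bound over $\{\underline\sigma<n^{-C}\}$ is at most $e^{-n^2}$ for large $C$. So $\underline\sigma\ge n^{-C}$ w.h.p.

Given such a $\Sigma$ and the other latent variables, $Z_i$ has law proportional to $\phi_\Sigma(X_i-z)(\alpha+\sum_{j\ne i}\delta_{Z_j})(dz)$. The ball of radius $n^{-C}$ around $X_i$ has $\alpha$-mass at least $e^{-\text{polylog}}$. Hence
$$\Pr\big(|\Sigma^{-1/2}(X_i-Z_i)|>r\mid\Sigma\big)\le e^{\text{polylog}-r^2/2}.\tag{5}$$
The other bounds in (b) are elementary. The last follows from $p(X_i)\ge E_i\phi_\Sigma(X_i-Z_i)/(n+1)$.

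For (c), note that by (b) every cluster is an atom of $M$ of mass at least $n^{-3}$. Under $\mathcal G$, the number of such atoms is Poisson with mean $O(\log n)$. It exceeds $k$ with probability at most $n^Ce^{-k}$.

On $\{\underline\sigma\ge2h\}$ the function $p$ has the form $K_h\nu$. So by (4) the density in (3) is at most $\exp(h^{-d^*}\text{polylog})$ there. A union bound over dyadic $h\in[n^{-2},1]$ proves (c), which is trivial when $\underline\sigma<1/n$. ∎

### 3.2 Reduction to a spherical kernel

Given a balanced $\Sigma$, make the change of variables $x\mapsto\sigma\Sigma^{-1/2}x$. This turns the kernel into $\varphi_\sigma$ and preserves differences of $\ell$. The map and its inverse have norm $\lesssim1$. So the radius of the data, the parameters of $\alpha$ and all Hölder norms change only by polylog factors.

A mixture with kernel $\varphi_h$ in the new coordinates is a mixture with kernel $\varphi_{h'}$, $h'\gtrsim h$, in the old ones. So Lemma 6(a) persists for $h\ge n^{-3/2}$.

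The arguments of Sections 3.3, 4, 6 and 7.1 are conditional on $\Sigma$ and tolerate these polylog factors. In those sections we take $\Sigma=\sigma^2I$ with $\sigma\ge n^{-C}$.

### 3.3 An approximate score equation

For maximum likelihood estimators, score equations give closeness to $\mathbb P_n$ in weak norms (Nickl, 2007). We need a substitute for posterior draws. Put $\xi=(z-x)/\sigma$ and $\|u\|_n^2=\mathbb P_nu^2$, and define
$$R(u)=\sqrt n\Big(\mathbb P_nu-\int up\Big),\qquad\langle\Psi\rangle(x)=\frac1{p(x)}\int\Psi(x,z)\varphi_\sigma(x-z)M(dz).$$

**Lemma 7.** Fix $J\ge0$. On the event of Lemma 6, the following holds for every $\lambda\ge\max(1,1/\sigma)$. If $|D_x^k\Psi|\le\lambda^{|k|}(1+|\xi|)^J$ for all $k$, then $u=\langle\Psi\rangle$ satisfies
$$|R(u)|\lesssim\lambda^{d^*/2}\min\big\{1,\ \|u\|_n+(\lambda^{d^*}/n)^{1/2}\big\}.$$

*Proof.* The lower bound on $p(X_i)$ and Gaussian tails give $\langle(1+|\xi|)^J\rangle(X_i)\lesssim1$, so $|u(X_i)|\lesssim1$. Also $\int|u|p\le C$. Thus $|R(u)|\lesssim\sqrt n$, which settles the case $\lambda^{d^*}\ge n$.

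Otherwise put $h=1/(\lambda\log n)$. Fix $z$ and let $f=\Psi(\cdot,z)\varphi_\sigma(\cdot-z)$. Leibniz's rule and (1) give
$$|D^kf|\le\lambda^{|k|}\big(1+|\xi|+\sqrt{|k|}\big)^{|k|}(1+|\xi|)^J\varphi_\sigma(x-z).$$
Define $\tilde f=\sum_{j\ge0}(-h^2\Delta/2)^jf/j!$. Using $(1+|\xi|+\sqrt{2j})^{2j}\le4^j\{(1+|\xi|)^{2j}+(2j)^j\}$, the series is absolutely bounded by
$$3(1+|\xi|)^J\exp\{2d(1+|\xi|)^2/(\log n)^2\}\,\varphi_\sigma(x-z).$$
It therefore converges in $L^1$, and Fourier transformation shows that $K_h\tilde f=f$.

Let $s^2=\sigma^2-h^2$. Then $\varphi_\sigma=K_h\varphi_s$ and $\varphi_s(x-z)\ge e^{-|\xi|^2/(\log n)^2}\varphi_\sigma(x-z)$. Hence $|\tilde f|\lesssim\varphi_s(\cdot-z)$ on $\{|\xi|\le\log n\}$. The integral of $|\tilde f|$ over the complement is at most $n^{-2}$.

Integrate over $M(dz)$. We obtain $t_0\gtrsim1$ such that, for $|t|\le t_0$, we have $|tu(X_i)|\le1/2$ and
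$$p(1+tu)=K_h\nu_t,$$
where the negative part of the signed measure $\nu_t$ has mass at most $1/n$. Apply Lemma 6(a) to its positive part. Since $\log(1+y)\ge y-y^2$ for $y\ge-1/2$,
$$t\sqrt n\,R(u)-nt^2\|u\|_n^2\lesssim\lambda^{d^*}.$$
Choose $t$ with the sign of $R(u)$ and $|t|=\min\{t_0,(\lambda^{d^*}/n)^{1/2}/\|u\|_n\}$. ∎

## 4. Comparison with the Dirichlet posterior

Let $\gamma>d^*/2$ be a noninteger, and let $\lambda=\sigma^{-\theta}$ for a fixed $\theta\in(0,1]$. Let $L_\lambda$ be a smooth low-pass filter whose Fourier multiplier is $1$ on $B_{\lambda/2}$ and $0$ off $B_\lambda$. If $\|g\|_{C^\gamma}\le C$, the Jackson and Bernstein inequalities show that $g_0=L_\lambda g$ satisfies, for all $k$,
$$\|g-g_0\|_\infty\le C\lambda^{-\gamma},\quad\|D^kg_0\|_\infty\le C\lambda^{(|k|-\gamma)_+},\quad\|D^kg_0\|_{C^\gamma}\le C\lambda^{|k|}.\tag{6}$$

**Proposition 8.** Let $0<c<\min(1,\gamma-d/2)$. W.h.p., if $\sigma\le1$,
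$$\sqrt n\|p-M^*\|_\gamma\lesssim\lambda^{-c}+\lambda^{-\gamma}\sigma^{-d^*/2}+\frac{N_{\rm cl}\,\sigma^{\min(\gamma,2)}}{\sqrt n}+\sup_{\|g\|_{C^\gamma}\le1}\sum_{2\le|k|<\gamma}\sigma^{|k|}\big|R(D^kg_0\,\langle\xi^k\rangle)\big|.$$

*Proof.* **Localization.** Let $\|g\|_{C^\gamma}\le1$. Take a smooth cutoff $\zeta$ with bounded derivatives, supported in a ball of polylog radius, and equal to $1$ within distance $\log n$ of all $X_i$ and $Z_i$. By Lemma 6(b), $\zeta$ can be chosen nonrandom. For $\tilde g=(1-\zeta)g$,
$$\Big|\int\tilde gp-M^*\tilde g\Big|=\frac{|\sum_iE_iK_\sigma\tilde g(Z_i)+\Gamma(K_\sigma\tilde g-\tilde g)|}{n+1}\lesssim\frac{\sigma^{\min(\gamma,1)}}n.$$
So we may replace $g$ by $\zeta g$. Fix $s\in(d/2+c,\gamma)$. Then
$$\int|\hat g(\omega)|^2(1+|\omega|)^{2s}d\omega\lesssim1.\tag{7}$$

**High frequencies.** Write $g-g_0=\sum_{j\ge1}(L_{2^j\lambda}-L_{2^{j-1}\lambda})g$. Lemma 7, with $\Psi$ independent of $z$, gives
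$$|R(g-g_0)|\lesssim\sum_{j\ge1}(2^j\lambda)^{-\gamma}(2^j/\sigma)^{d^*/2}\lesssim\lambda^{-\gamma}\sigma^{-d^*/2}.$$

Let $e_\omega(x)=e^{i\omega\cdot x}$. By Fourier inversion, Cauchy–Schwarz and (7), uniformly in $g$,
$$n|(\mathbb P_n-M^*)(g-g_0)|^2\lesssim\int_{|\omega|\ge\lambda/2}n|(\mathbb P_n-M^*)e_\omega|^2(1+|\omega|)^{-2s}d\omega.$$
Given $\Sigma$, the right side has mean $O(\lambda^{d-2s})$, so it is $\lesssim\lambda^{-2c}$ w.h.p. Together these two bounds control $\sqrt n\{\int(g-g_0)p-M^*(g-g_0)\}$.

**An identity.** For a smooth function $b$ with bounded derivatives, define
$$Sb=\langle b(z)+\nabla b(z)\cdot(x-z)\rangle.$$
This is the score for simultaneously reweighting and moving the atoms of $M$. Since $\int(Sb)p=Mb$,
$$\sqrt n\Big(\int bp-M^*b\Big)=R(Sb-b)+\sqrt n\{Mb-M^*b-\mathbb P_n(Sb-b)\}.\tag{8}$$
Put $Y_i=b(Z_i)-b(X_i)$ and $V_i=\nabla b(Z_i)\cdot(X_i-Z_i)$. The expression in braces equals
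$$\sum_i\Big(\frac{E_i}{n+1}-\frac1n\Big)Y_i+\frac1n\sum_i\big(Y_i+V_i-E[Y_i+V_i\mid M,\Sigma]\big)-\frac1n\sum_iV_i.\tag{9}$$

Let $\mathcal C$ be generated by $\Sigma$ and the partition into clusters, and let $a$ be the density of $\alpha$. Given $\mathcal C$, the cluster locations are independent. The location $\vartheta$ of a cluster $I$ has the Gaussian density $\pi_I(\vartheta)\propto a(\vartheta)\prod_{i\in I}\varphi_\sigma(X_i-\vartheta)$. Thus
$$\sum_{i\in I}V_i=\sigma^2\,\nabla b(\vartheta)\cdot\{\nabla\log\pi_I(\vartheta)-\nabla\log a(\vartheta)\}.$$
Under $\pi_I$ we have $E|\nabla\log a|^2\lesssim1$ and $E|\nabla\log\pi_I|^2\lesssim|I|/\sigma^2$. Integration by parts gives $E[\nabla b\cdot\nabla\log\pi_I]=-E\Delta b$. Summing over clusters,
$$\Big|E\Big[\sum_iV_i\,\Big|\,\mathcal C\Big]\Big|\lesssim N_{\rm cl}\sigma^2(\|\Delta b\|_\infty+\|\nabla b\|_\infty),\qquad\mathrm{Var}\Big(\sum_iV_i\,\Big|\,\mathcal C\Big)\lesssim n\sigma^2\|\nabla b\|_\infty^2.\tag{10}$$
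For $b=g_0$, the conditional mean contributes the third term of the proposition, by (6).

**Fluctuations.** Let $T(b)$ be $\sqrt n$ times (9), with the last sum centred given $\mathcal C$. It is linear in $b$.

For $b=e_\omega$, (5) gives $E[|Y_i|^2+|V_i|^2\mid\Sigma]\lesssim\sigma^2|\omega|^2$. In the first sum of (9), the $E_i$ are independent of $Z$. In the second, the terms are conditionally independent and centred. Together with (10), this yields
$$E[|T(e_\omega)|^2\mid\Sigma]\lesssim\sigma^2|\omega|^2.$$
By (7), uniformly in $g$,
$$|T(g_0)|^2\lesssim\int_{|\omega|\le1/\sigma}|T(e_\omega)|^2(1+|\omega|)^{-2s}d\omega.$$
The right side has conditional mean $\lesssim\sigma^{2c}$. So $\sup_g|T(g_0)|\lesssim\lambda^{-c}$ w.h.p.

**The remaining term.** Put $J=\lceil\gamma\rceil$. Taylor expansion at $x$ gives
$$g_0(z)+\nabla g_0(z)\cdot(x-z)=g_0(x)+\sum_{2\le|k|<\gamma}\frac{1-|k|}{k!}\sigma^{|k|}D^kg_0(x)\xi^k+\Psi(x,z).$$
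The first-order terms cancel. The remainder has the form
$$\Psi(x,z)=\sigma^J\sum_{|k|=J}\xi^k\int_0^1D^kg_0(x+t(z-x))\,w_k(dt)$$
for fixed finite signed measures $w_k$.

By (6), $|D^i_x\Psi|\le C\sigma^\gamma(C/\sigma)^{|i|}(1+|\xi|)^J$ for all $i$. Lemma 7 gives $|R(\langle\Psi\rangle)|\lesssim\sigma^{\gamma-d^*/2}$. Substituting into (8) finishes the proof. ∎

**Proof of Theorem 1(a).** Since $d^*\le3$, we may decrease $\gamma$ to a noninteger in $(d^*/2,2)$, as close to $\min(\gamma,2)$ as desired. The last sum in Proposition 8 is then empty.

Take $\theta=1$. By Lemma 6(c), $N_{\rm cl}/\sqrt n\le N_{\rm cl}^{1/2}\lesssim\sigma^{-d^*/2}$. Hence
$$\sqrt n\|P-P^*\|_\gamma=\sqrt n\|p-M^*\|_\gamma/|M|\lesssim\sigma^c+\sigma^{\gamma-d^*/2}.$$
For small $\sigma$, an arbitrarily slight decrease of the exponent absorbs the logarithms. ∎

## 5. The posterior bandwidth

In this section and the next, assume (H$_\beta$). Choose a polylog $r_n$ such that $P_0(B_{r_n/2}^c)\le n^{-2}$ and $f_0\le n^{-2}$ off $B_{r_n/2}$.

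The relative Vapnik–Chervonenkis inequality (Boucheron, Bousquet and Lugosi, 2005, Theorem 5.1) gives, w.h.p. and for all parallelepipeds $Q$,
$$|\mathbb P_n(Q)-P_0(Q)|\le C\big\{\sqrt{P_0(Q)\log n/n}+\log n/n\big\}.\tag{11}$$

**A reference mixture.** Choose a bounded, compactly supported $\rho$ with integral one such that the moments of $\varphi_1*\rho$ of orders $1,\dots,\lceil\beta\rceil$ vanish. This amounts to a triangular system for finitely many moments of $\rho$. For small $h$, put $\rho_h=h^{-d}\rho(\cdot/h)$ and
$$F_h(dz)=1_{B_{3r_n}}(z)\,(\rho_h*f_0)(z)\,dz,\qquad q_h=K_hF_h.$$

Within distance $\sqrt h$ of any $x\in B_{3r_n}$, we have $f_0=(1+o(1))f_0(x)$, and the $C^\beta$ norm of $f_0$ is $\lesssim f_0(x)$. Hence $0\le F_h\le2P_0$. Taylor expansion of $f_0$ gives, on $B_{2r_n}$ and for each fixed $j$,
$$|q_h-f_0|\lesssim h^\beta f_0,\qquad|D^jq_h|\lesssim h^{-(|j|-\beta)_+}f_0.\tag{12}$$
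Indeed, distances beyond $\sqrt h$ contribute $O(e^{-c/h})$. This is negligible because $f_0\ge e^{-\text{polylog}}$ on $B_{2r_n}$ and $h$ is small.

**Lemma 9.** W.h.p. $\det\Sigma^{1/2}\gtrsim h_n^{d^*}$. If (S$_\beta$) holds, then w.h.p. also $\sigma\lesssim h_n$, and $\Sigma$ is balanced for a suitable $A$.

*Proof.* Put $q=q_{h_n}$ and $y=(q/f_0-1)1_{B_{r_n}}$. W.h.p. all the data lie in $B_{r_n}$, and $\int_{B_{r_n}^c}q\le1/n$. By the Chebyshev and Markov inequalities, w.h.p.
$$\ell(q)-\ell(f_0)\ge n(\mathbb P_n-P_0)y-n\mathbb P_ny^2-1\ge-(1+nP_0y^2)\log n.$$
By (12), $nP_0y^2\lesssim h_n^{-d^*}$.

The prior predictive density of the data is at least $e^n\mathcal Z$, because $t^ne^{-nt}\le e^{-n}$. By (4) it is therefore w.h.p. at least $e^{-\Lambda_n}\prod_if_0(X_i)$, where $\Lambda_n=h_n^{-d^*}$polylog.

The usual change of measure now gives the following principle: *an event involving data and parameters that has probability $o(e^{-\Lambda_n})$ under the Bayesian model fails w.h.p.*

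Under the Bayesian model, $N_{\rm cl}$ is a sum of independent Bernoulli variables with total mean $O(\log n)$. So $Ee^{N_{\rm cl}}\le n^C$, and w.h.p. $N_{\rm cl}\le3\Lambda_n$. By Lemma 6(b) and (11), each cluster contains $\lesssim1+n\det\Sigma^{1/2}$ observations. Therefore
$$n\lesssim\Lambda_n(1+n\det\Sigma^{1/2}).$$
Since $\Lambda_n\le n^{1-c}$, this proves the first claim.

Now assume (S$_\beta$). Let $k$ be an even Schwartz function on $\mathbb R$ with $1_{[-1/2,1/2]}\le\hat k\le1_{[-1,1]}$. For unit vectors $e$ put
$$g_e(x)=r^\beta\Big\{f_0(x)-\int f_0(x-te/r)k(t)\,dt\Big\},\qquad r=\frac1{h_n(\log n)^{C'}}.$$
Since $f_0\in C^\beta(\mathbb R^d)$, we have $\|g_e\|_\infty\le C$. Plancherel's identity and (S$_\beta$) give $P_0g_e\ge3\tau$, where $\tau=cr^{-\beta}(\log r)^{-C}$. Choose $C'$ so that $n\tau^2/\Lambda_n\to\infty$.

We also have $\|g_e-g_{e'}\|_\infty\le Cr^\beta|e-e'|^{\min(\beta,1)}$. Hoeffding's inequality on a net of polynomial size gives $\inf_e\mathbb P_ng_e\ge2\tau$ w.h.p.

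Let $e$ be a top eigenvector of $\Sigma$. If $\sigma\ge(\log n)/r$ and $\underline\sigma\ge n^{-C}$, then
$$|Pg_e|\le r^\beta\int_{|\omega\cdot e|\ge r/2}e^{-\omega^T\Sigma\omega/2}d\omega\le\tau.$$
This forces $(\mathbb P_n-P)g_e\ge\tau$. Under the Bayesian model that event has probability at most $e^{-cn\tau^2}$, so it fails w.h.p. Hence $\sigma\lesssim h_n$.

Finally, if $d\ge2$ then $d^*=d$, and $\underline\sigma\ge\det\Sigma^{1/2}/\sigma^{d-1}\gtrsim h_n$. ∎

## 6. Local analysis

**Lemma 10.** Let $m$ be a large integer, and let $w=K_1\nu$ for a signed measure with $|\nu|\le e^m$. For a unit cube $Q$, put $w_Q=\|w\|_{L^2(Q)}+e^{-m}$. Then, for all $k$,
$$\sup_Q|D^kw|\le(m+1)^d(2m^2)^{|k|}\sqrt{k!}\;w_Q.$$

*Proof.* For $|k|>m$ this follows from $|D^kw|\le e^m\sqrt{k!}$.

For $|k|\le m$ and $y\in Q$, let $T$ be the Taylor polynomial of $w$ at $y$ of degree $m$. By (2), $\|T\|_{L^2(Q)}\le w_Q$. On a unit cube, the Markov and Nikolskii inequalities state that $\|\partial_jT\|_\infty\le2m^2\|T\|_\infty$ and $\|T\|_\infty\le(m+1)^d\|T\|_2$. Apply them to $D^kw(y)=D^kT(y)$. ∎

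Put $N(x)=n\sigma^df_0(x)$.

**Proposition 11.** There is a polylog $N_0$ such that the following holds w.h.p. when $\sigma$ is small. For all $x$,
$$p(x)\lesssim f_0(x)+(n\sigma^d)^{-1}.\tag{13}$$
For each fixed $j$ and all $x$ with $N(x)\ge N_0$,
$$p(x)\gtrsim f_0(x),\qquad\sigma^{|j|}|D^j(p-q_\sigma)(x)|\lesssim f_0(x)\{\sigma^\beta+N(x)^{-1/2}\}.\tag{14}$$

*Proof.* By Lemma 6(b), $n\sigma^dp(x)\lesssim1+\#\{i:|X_i-x|\le\sigma\,\text{polylog}\}$. With (11), this gives (13).

For (14) we choose polylog quantities $m,U,L,\Lambda,N_0$, in that order, and finally the exponent in "small". Take an integer $m\ge(\log n)^2$ such that $p(X_i)\ge e^{-m}\|f_0\|_\infty$ for all $i$ on the event of Lemma 6. The quantity $L$ is also an integer.

**Step 1: local optimality.** For $x_0\in\sigma\mathbb Z^d\cap B_{r_n}$, let $W=x_0+\sigma[-Lm,Lm]^d$. The gamma process is independent on disjoint sets. So, given $\Sigma$ and $M|_{W^c}$, the law of $M|_W$ is $\mathcal Z_W^{-1}e^{\ell(p)}$ times its gamma prior, where $\mathcal Z_W$ is the conditional normalizing constant.

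Hence $\ell(p)\ge\log\mathcal Z_W-m$, except with probability $e^{-m}$. There are at most $n^C$ points $x_0$, so w.h.p. this holds for all of them.

Let $M'\ge M/2$ be any measure with $|M'|\le4$ that agrees with $M$ off $W$. Then $K_\sigma M'(X_i)\ge e^{-\text{polylog}}$. Lemma 5, applied to $M'|_W$ with sufficiently high precision, gives $\log\mathcal Z_W\ge\ell(K_\sigma M')-\text{polylog}$. Thus, for a polylog $\Lambda$ and all such $x_0$ and $M'$,
$$\ell(K_\sigma M')-\ell(p)\le\Lambda.$$

Fix $x_0$ with $N:=N(x_0)\ge N_0/2$, and use the coordinate $y=(x-x_0)/\sigma$. Divide densities by $f_0(x_0)$ and mixing measures by $\sigma^df_0(x_0)$. Keep the same symbols, and write $q=q_\sigma$. Let $\mu$ put mass $1/N$ at each rescaled observation. With $p'=K_1M'$, the last display becomes
$$\int\log(p'/p)\,d\mu-\int(p'-p)\le\Lambda/N.\tag{15}$$

On and near $W$ we have $1/2\le f_0\le2$. Below, $Q$ ranges over the unit lattice cubes in $W$. By (11), $1/4\le\mu(Q)\le4$, and every box $Q'\subset Q$ satisfies $|\mu(Q')-\int_{Q'}f_0|\lesssim N^{-1/2}$. The fundamental theorem of calculus in each coordinate gives, for smooth $u$,
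$$\Big|\int_Qu\,(d\mu-f_0\,dy)\Big|\lesssim N^{-1/2}\max_{j\in\{0,1\}^d}\sup_Q|D^ju|.\tag{16}$$

**Step 2: crude bounds.** Let $y_0\in Q$, and apply (15) to $M'=M+\delta_{y_0}$. If $N_0\ge2\Lambda$, this gives $\mu(Q)\log(1+c/\sup_Qp)\le2$. So $p(y_1)\ge c$ for some $y_1\in Q$.

Cauchy–Schwarz in the mixing integral gives
$$p(y_1)^2\le e^{|y_1-y_0|^2}\,p(y_0)\,p(2y_1-y_0).$$
Together with (13), this yields
$$U^{-1}\le p\le U\quad\text{on }W,$$
for a polylog $U$ that does not depend on $L$.

**Step 3: a smooth cutoff almost commutes with convolution.** Put
$$\chi(z)=e^{-|z|^2/(2L^2)},\quad\psi=K_1\chi,\quad\nu=F_\sigma-M,\quad w=K_1\nu=q-p,\quad v=K_1(\chi\nu).$$
Note that $|\nu|\le4n\le e^m$. We have the identity
$$v=\sum_k\frac{D^k\psi\;D^kw}{k!}.$$
For a point mass $\nu$ this is the Hermite expansion of $\chi(y+\cdot)$. The general case follows by integration, with absolute convergence by (1).

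The function $\psi$ is a multiple of a Gaussian density with variance $L^2+1$. So (1) gives $|D^k\psi|\le\psi\,(4m/L)^{|k|}\sqrt{k!}$ on $W$. Put $\psi_Q=\sup_Q\psi$. For $L\ge Cm^3$ we have $\inf_Q\psi\ge\psi_Q/2$, and Lemma 10 gives
$$\sup_Q|v-\psi w|\le Cm^{d+3}L^{-1}\psi_Qw_Q.\tag{17}$$

Fix $L\ge CU^2m^{d+3}$ with $C$ large, and define
$$\mathcal E^2=\sum_Q\psi_Qw_Q^2.$$
Since $\|w\|_{L^2(Q)}^2\ge w_Q^2/2-e^{-2m}$, Step 2 and (17) imply
$$\int_W\frac{vw}p\ge\frac{\mathcal E^2}{8U}-\frac1n.\tag{18}$$
Lemma 10, applied to $v$ and to $p$, also gives $\sup_Q|D^j(v/p)|\lesssim\psi_Qw_Q+e^{-m}$ for $|j|\le d$.

**Step 4: moving locally toward the truth.** For $0<t\le1/2$, take $M'=M+t\chi1_W\nu$ in (15). This is admissible, since $M'\ge M/2$.

By Gaussian tails, $K_1(\chi1_W\nu)-v1_W$ is at most $e^{-m^2/5}$ in both $L^1$ and $L^\infty$. This is negligible, because $p\ge e^{-m}$ at every observation. Using $\log(1+y)\ge y-y^2$, we obtain
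$$t\int_W\frac vp\,(d\mu-p\,dy)-t^2\int_W\frac{v^2}{p^2}\,d\mu\le\frac{2\Lambda}N.$$

Split $d\mu-p\,dy=w\,dy+(f_0-q)\,dy+(d\mu-f_0\,dy)$. Bound the three resulting integrals by (18), (12) and (16) respectively. Also use $\sum_Q\psi_Qw_Q\lesssim\mathcal E$. With $\eta=\sigma^\beta+N^{-1/2}$, we get, for some polylog $U'$,
$$t\Big(\frac{\mathcal E^2}{8U}-U'\eta\,\mathcal E\Big)-t^2U'\mathcal E^2\le\frac{3\Lambda}N.$$
Taking $t=1/(16UU')$ gives $\mathcal E\lesssim\eta$.

The cubes adjacent to the origin have $\psi_Q\ge1/2$. On them, Lemma 10 gives $|D^jw|\lesssim\eta$. Every $x$ with $N(x)\ge N_0$ lies in such a cube for some admissible $x_0$. Undoing the rescaling proves (14). ∎

## 7. Remaining proofs

### 7.1 Proof of Theorem 1(b)

Here $d^*=d$. Decrease $\gamma$ to a noninteger in $(d/2,\beta+2)$, and choose $\theta<1$ with $\theta\gamma>d/2$.

Lemma 9 gives $\sigma\gtrsim h_n$, so $(n\sigma^d)^{-1/2}\lesssim\sigma^\beta$. By Lemma 6(c),
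$$N_{\rm cl}\sigma^2/\sqrt n\lesssim\sigma^{2+\beta-d/2}.$$
The first three terms in Proposition 8 are therefore $\lesssim\sigma^c$ for some $c>0$.

Fix $k$ with $2\le|k|<\gamma$. Expanding $\xi^k$ in Hermite polynomials gives $\langle\xi^k\rangle=\sum_{j\le k}c_{kj}\sigma^{|j|}D^jp/p$, for constants $c_{kj}$. Let $\zeta$ be a smooth cutoff equal to $1$ on $B_{r_n}$ and supported in $B_{2r_n}$. Put
$$\tilde a=\zeta\sum_{j\le k}c_{kj}\sigma^{|j|}\frac{D^jq_\sigma}{q_\sigma},\qquad a_k=L_{1/\sigma}\tilde a.$$
By (12) and the quotient rule, $\|D^i\tilde a\|_\infty\lesssim\sigma^{-(|i|-\beta)_+}$ for each fixed $i$. Jackson's inequality and interpolation then give
$$\|a_k-\tilde a\|_\infty\lesssim\sigma^\beta,\qquad\|a_k\|_\infty\lesssim1,\qquad\|a_k\|_{C^\gamma}\lesssim\sigma^{-\max(1,\gamma-\beta)}.$$

At every observation,
$$|\langle\xi^k\rangle-a_k|(X_i)\lesssim\sigma^\beta+N(X_i)^{-1/2}.$$
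This follows from (14) if $N(X_i)\ge N_0$, and otherwise from $|\langle\xi^k\rangle(X_i)|\lesssim1$. Markov's inequality on $B_{r_n}$ gives $\mathbb P_n(1/f_0)\lesssim1$ w.h.p. Hence $\|\langle\xi^k\rangle-a_k\|_n\lesssim\sigma^\beta$.

Apply Lemma 7, with frequency parameter $C/\sigma$, to $\Psi=D^kg_0(x)\{\xi^k-a_k(x)\}$ divided by a polylog. This gives
$$\sigma^{|k|}\big|R\big(D^kg_0\,(\langle\xi^k\rangle-a_k)\big)\big|\lesssim\sigma^{2+\beta-d/2}.$$
For the other part, (6) and the product inequality in $C^\gamma$ give
$$\sigma^{|k|}\|a_kD^kg_0\|_{C^\gamma}\lesssim(\sigma\lambda)^2+\sigma^{2-\max(1,\gamma-\beta)}\lesssim\sigma^c.$$

Write $\mathcal D=\sqrt n\|p-M^*\|_\gamma$, which is finite. The Dirichlet process limit theorem quoted in Section 7.2 gives $\sqrt n\|M^*-\mathbb P_n\|_\gamma\lesssim1$ w.h.p. So $|R(u)|\lesssim(1+\mathcal D)\|u\|_{C^\gamma}$ for all $u$.

Proposition 8 now reads $\mathcal D\lesssim\sigma^c(1+\mathcal D)$. For small $\sigma$ this implies $\mathcal D/|M|\le\sigma^{c/2}$. ∎

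### 7.2 Proof of Theorem 2

We use two known results.

- Under (T), the unit ball of $C^\gamma(\mathbb R^d)$ with $\gamma>d/2$ is $P_0$-Donsker (van der Vaart and Wellner, 1996, Example 2.10.25).
- On any uniformly bounded $P_0$-Donsker class, $\sqrt n(P^*-\mathbb P_n)$ converges conditionally to the $P_0$-Brownian bridge (Ghosal and van der Vaart, 2017, Theorem 12.2).

By Theorem 1, it remains to show that w.h.p. $\Sigma$ is balanced and $\sigma$ is small.

*Case 1.* Fix $C$ and put $r=(\log n)^{C+1}$. By (R) there is a nonrandom $\omega$ with $r\le|\omega|\le r^2$ and $|P_0e_\omega|\ge n^{-1/4}$. W.h.p., therefore, $|\mathbb P_ne_\omega|\ge n^{-1/4}/2$.

Suppose $\sigma>(\log n)^{-C}$. Then $|\int e_\omega p|\le2e^{-(\log n)^2/2}$. Lemma 7, applied to the real and imaginary parts of $e_\omega$, gives $|\mathbb P_ne_\omega-\int e_\omega p|\lesssim n^{-1/2}$. This is a contradiction.

*Case 2.* Apply Lemma 9.

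*Case 3.* Here $\sigma$ is small by construction, but we must check that Theorem 1 applies. Restrict $G$ to $\{\sigma\le s_n\}$ without renormalizing, which gives the same posterior. The first bound in (G) is preserved, and so is the second for $s\le s_n/2$. Our proofs use the second bound only at $n^{-1/d^*}$, at $h_n$, and at values at most $\underline\sigma/2$. They therefore apply unchanged. ∎

### 7.3 Proof of Theorem 3

(a) If $\sigma$ is not small, then $\|p_{F,\Sigma}-f_0\|_\infty\lesssim1\lesssim\sigma^\beta$.

If $\sigma$ is small, use (13) where $N(x)<N_0$, and use (12) and (14) elsewhere. Lemma 9 gives $n\sigma^d\ge1$, so the bound holds for $p$. Dividing by $|M|$ adds an error $\lesssim n^{-1/2}$.

(b) By Lemma 9, $\Sigma$ is balanced, $\sigma^\beta\lesssim\varepsilon_n$, and $n\sigma^d\gtrsim nh_n^{d^*}=\varepsilon_n^{-2}$. Apply (a).

(c) Put $h=n^{-1/4}$ and $q=K_hf_0$. Since $f_0''=f_0-\delta_0$, the heat equation gives
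$$|q/f_0-1|\le C\big(h^2+he^{-x^2/(4h^2)}\big).$$
Thus $nP_0(q/f_0-1)^2\le Cnh^3=C/h$. The first part of the proof of Lemma 9 applies with this $q$ and $\Lambda_n\lesssim1/h$. It shows that w.h.p. $\sigma\gtrsim h$.

Let $b=\min(\sigma,h)$. By (2), $p_{F,\Sigma}$ is within $1/n$ of a polynomial of degree $\lceil\log n\rceil$ on $[-b,b]$. On that interval $f_0(x)=(1-|x|)/2+O(b^2)$.

By Bernstein's classical theorem, every polynomial of degree $k$ is at uniform distance at least $cb/k$ from $|x|$ on $[-b,b]$. Hence $\|p_{F,\Sigma}-f_0\|_\infty\gtrsim n^{-1/4}$. ∎

### 7.4 Proof of Corollary 4

(a) Put $s=h_n^{3/5}$ and $g_t=1_{(-\infty,t]}$. Let $\tilde g_t$ be $g_t$ smoothed by a fixed smooth probability kernel rescaled to $[-s,s]$. Then $\|\tilde g_t\|_{C^{3/2}}\le Ch_n^{-0.9}$.

Theorem 1(a) with $\gamma=3/2$ and $c=0.95$, together with Lemma 9, gives
$$\sqrt n\sup_t|(P-P^*)\tilde g_t|\lesssim h_n^{0.05}.$$
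Theorem 3(b) gives
$$\sqrt n\sup_t|(P-P_0)(g_t-\tilde g_t)|\lesssim\sqrt n\,s\,\varepsilon_n=h_n^{0.1}.$$
Finally, $\sqrt n\sup_t|(P^*-P_0)(g_t-\tilde g_t)|\to0$ in probability, by asymptotic equicontinuity of the empirical and Dirichlet distribution processes.

So $\sqrt n\sup_t|(P-P^*)g_t|\to0$ in probability. The claim follows from the limit theorem for $P^*$.

(b) Theorem 3(b) gives $\|\hat p-f_0\|_\infty\lesssim\varepsilon_n$ and $\hat r\lesssim\varepsilon_n$ w.h.p. It remains to show that $\hat r\gtrsim\varepsilon_n$.

Put $b_i=\phi_\Sigma(Z_i)$. W.h.p. $p(0)\ge f_0(0)/2$, so Lemmas 6(b) and 9 give $\sum_ib_i\gtrsim n$. By Lemma 6(b) and (11), all but a negligible part of this sum comes from $\lesssim nh_n^d$ indices. Cauchy–Schwarz gives
$$\sum_ib_i^2\gtrsim nh_n^{-d}=n^2\varepsilon_n^2.$$

This event depends only on $(Z,\Sigma)$. Given $(Z,\Sigma,\Gamma)$, the variable $p(0)$ is a constant plus $\sum_iE_ib_i/(n+1)$. It is log-concave with standard deviation $\gtrsim\varepsilon_n$, so its density is $\lesssim1/\varepsilon_n$.

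Also $|p_{F,\Sigma}(0)-p(0)|\lesssim n^{-1/2}$ w.h.p. Hence, for large $C$, the posterior probability that $p_{F,\Sigma}(0)$ lies within $\varepsilon_n(\log n)^{-C}$ of $\hat p(0)$ tends to zero in probability. Therefore $\hat r\gtrsim\varepsilon_n$ w.h.p. ∎
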